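# Sweedler theory for graphons and metric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach a universal measuring C\*-algebra to each pair of bounded symmetric kernels on probability spaces, and determine when it is nonzero. It follows that two graphons have the same homomorphism densities from all planar graphs if and only if their twin-free reductions are quantum isomorphic. Moreover, convergence of planar densities is governed by a quantum analogue of the cut distance. This extends the Mančinska–Roberson theorem to graph limits, and gives an approximate form of it for finite graphs. Applying the same framework to the distance kernel of a compact metric space, we prove Chirvasitu's conjecture that a compact quantum group action which contracts Lipschitz constants is isometric in the sense of Goswami.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Universal measuring algebras of kernels. 4. Quantum isomorphisms and graph limits. 5. Isometric actions on metric spaces.

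## 1. Introduction

Sweedler's measuring coalgebra $P(A,A')$ of two algebras [Swe] represents all families of homomorphisms from $A$ to $A'$ at once: a coalgebra map $C\to P(A,A')$ amounts to an algebra map from $A$ into the convolution algebra $\mathrm{Hom}(C,A')$. Aravantinos-Sotiropoulos and Vasilakopoulou [AV] developed a many-object form of this construction in double categories. There, convolution is an action, its parameterized adjoint provides the hom-objects of an enrichment, and the construction lifts from monads to their modules. The present paper treats two problems about symmetry in measure theory, and reduces the first to the study of an analogous hom-object.

The first problem concerns homomorphism counts. By a theorem of Lovász, a finite graph is determined by the numbers of homomorphisms into it. Mančinska and Roberson [MR] proved that counting only from *planar* graphs determines it precisely up to *quantum isomorphism*. Their result was extended to finite weighted structures in [CY], and to connected locally finite graphs in [RV].

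On the other hand, Lovász's theorem is the exact case of a limit theory: homomorphism densities determine a graphon up to weak isomorphism [BCL], and their convergence is governed by the cut distance [Lov]. Restricted versions of this theory exist for trees and paths [GR, Bök21] and, on the exact level, for bounded treewidth [Bök23]. For planar graphs, to our knowledge, neither a uniqueness theorem nor a distance was known. The finite arguments do not transfer directly, because a diffuse probability space carries no magic unitary matrices and its multiplication $L^2\otimes L^2\to L^2$ is unbounded.

We construct hom-objects $P(U,W)$ for kernels $U,W$, and a pseudometric $\delta_q$ on graphons. Our first main result (Theorem 4.2.1) can be pictured as

$$\text{equal planar densities}\iff P(U,W)\neq0\iff\text{quantum isomorphic reductions}\iff\delta_q(U,W)=0 .$$

The universal property is what connects these conditions: planar densities define a state on $P(U,W)$, its representations lift to quantum isomorphisms, and approximate quantum isomorphisms define a map out of it. Consequently, two graphons are $\delta_q$-close if and only if their planar densities are close (Theorem 4.2.2). In particular this holds for finite graphs, uniformly in their sizes.

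The second problem concerns a compact quantum group acting on a compact metric space. Goswami [Gos] calls the action isometric when it preserves the distance function, whereas Li [Li] and Quaegebeur–Sabbe [QS] ask that it contract Lipschitz constants. The two notions agree for finite spaces [QS], and Goswami asked whether they always do. Chirvasitu [Chi] proved that the first implies the second, placed a tower of Wasserstein conditions between them, and conjectured that all are equivalent. Our second main result (Theorem 5.2.2) proves this conjecture, by showing that a contractive action is a measuring for the distance kernel.

Several ingredients have well-known origins. Algebras representing coactions go back to Manin and Tambara [Tam], and their many-object form appears in Bichon's cogroupoids [Bic]. The state in Section 3.3 adapts the Tannaka–Krein construction of [BDV], which was applied to graphs in [BCE+, RV]. Describing graphons through eigenfunctions follows [Sze], the subdivision of edges follows [BCL], and the final compactness argument follows [Bök21]. The integral operator of a metric was used in connection with isometric actions in [CG].

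**Outline.** Section 2 collects the results we quote. Section 3 constructs the hom-objects and decides when they vanish. Section 4 lifts measurings to Hilbert modules and obtains the results on graphons. Section 5 treats metric spaces.

## 2. Preliminaries

This section fixes notation and states the known facts on which the proofs rely.

### 2.1. Measurings and enrichment

In a braided monoidal closed and locally presentable double category, monads are enriched in comonads, and modules in comodules [AV]. The construction has three steps: one represents maps into convolution objects, obtains composition from the action, and lifts the result to modules.

For a finite-dimensional coalgebra $C$, the convolution algebra is $A'\otimes C^*$. We replace $C^*$ by an arbitrary unital C\*-algebra $B$, because finite-dimensional parameters do not detect all quantum isomorphisms of graphs [AMR+]. The base of enrichment thus becomes the category of *compact quantum spaces*, namely the opposite of the category of unital C\*-algebras (zero allowed) with the minimal tensor product. The theorems of [AV] do not apply verbatim in this setting, but Sections 3.1 and 4.1 contain analogues of the three steps.

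### 2.2. Kernels and graphons

All probability spaces have separable $L^2$. A *kernel* on $(X,\mu)$ is a bounded symmetric measurable function $W\colon X\times X\to\mathbb R$. A *graphon* is a kernel on $[0,1]$ with values in $[0,1]$; finite graphs are regarded as step graphons. The *density* of a finite simple graph $F$ is

$$t(F,W)=\int\prod_{vw\in E(F)}W(x_v,x_w)\prod_v d\mu(x_v).$$

The integral operator $T_W$ on $L^2(X)$ is self-adjoint and Hilbert–Schmidt. For $\lambda\neq0$, its eigenspace $E^W_\lambda$ is finite-dimensional and consists of bounded functions. We fix a real orthonormal basis $(e_i)$ of it, and identify the spectral projection $P^W_\lambda$ with its kernel $\sum_ie_i(x)e_i(y)$. Thus $W=\sum_\lambda\lambda P^W_\lambda$ in $L^2(X\times X)$.

Let $\mathcal A_W\subseteq L^\infty(X)$ be the unital $*$-algebra generated by the $E^W_\lambda$, and let $X^\circ$ be $X$ with the $\sigma$-algebra they generate. By the above expansion, $W$ defines a kernel $W^\circ$ on $X^\circ$ with the same densities, called its *reduction*. For a finite graph, reduction merges twin vertices. Notice that $\mathcal A_W$ is dense in $L^2(X^\circ)$ and weakly dense in $L^\infty(X^\circ)$.

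The *cut distance* of graphons is $\delta_\square(U,W)=\inf_\varphi\|U-W^\varphi\|_\square$, where $\varphi$ ranges over invertible measure-preserving maps of $[0,1]$ and $\|K\|_\square=\sup_{I,J}|\int_{I\times J}K|$. The following facts are in [Lov, Chapters 8–11].

- **(G1)** Graphons form a compact pseudometric space under $\delta_\square$.
- **(G2)** $\delta_\square(W_n,W)\to0$ if and only if $t(F,W_n)\to t(F,W)$ for all simple $F$.
- **(G3)** If $|K|\le1$, then $\|T_K\|^4\le t(C_4,K)\le4\|K\|_\square$.

### 2.3. Compact quantum groups and their actions

This subsection is needed only in Section 5. A compact quantum group $(Q,\Delta)$ has a Haar state $h$, a dense Hopf $*$-algebra $\mathcal Q$ with counit $\varepsilon$ and antipode $\kappa$, and a reduced quotient $r\colon Q\to Q_r$ on which $h$ is faithful. We use the following standard facts [NT, Chapter 1].

- **(Q1)** The map $r$ is injective on $\mathcal Q$, and $(\mathrm{id}\otimes r)\Delta=\Delta'r$ for a $*$-homomorphism $\Delta'\colon Q_r\to Q\otimes Q_r$.
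- **(Q2)** A finite-dimensional unitary corepresentation $u$ of $Q_r$ has entries in $r(\mathcal Q)\cong\mathcal Q$. It satisfies $\varepsilon(u_{ij})=\delta_{ij}$ and $\kappa(u_{ij})=u_{ji}^*$, and $(\mathrm{id}\otimes h)(u)$ is an orthogonal projection.

An *action* on a compact space $X$ is a coassociative unital $*$-homomorphism $\rho\colon C(X)\to C(X)\otimes Q$ such that $\rho(C(X))(1\otimes Q)$ spans a dense subspace. We write $\rho_x(f)=\rho(f)(x)$. The action is *faithful* if these elements generate $Q$.

- **(Q3)** The finite-dimensional, conjugation-closed subspaces of $C(X)$ on which $\rho$ restricts to a $\mathcal Q$-comodule structure form a directed family with dense union [Pod].
- **(Q4)** If the action is faithful, then $h$ is a trace [Hua, Theorem 3.16].

As in [CG], when discussing isometric actions we assume that the action is faithful and that $\kappa$ is bounded on $Q$. By (Q4), the latter is automatic for $Q_r$.

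**Definition 2.3.1.** Let $(X,d)$ be a compact metric space and put $d_x=d(x,-)$. An action $\rho$ is *(D)-isometric* if $\rho_y(d_x)=\kappa(\rho_x(d_y))$ for all $x,y\in X$. It is *Lipschitz-contractive* if $(\mathrm{id}\otimes\omega)\rho$ does not increase Lipschitz constants, for any state $\omega$ of $Q$.

By [Chi], (D)-isometric actions are Lipschitz-contractive.

## 3. Universal measuring algebras of kernels

In this section we construct the enrichment, and then decide which of its hom-objects vanish (Proposition 3.3.1). Throughout, $U$ is a kernel on $(X,\mu)$ and $W$ is a kernel on $(Y,\nu)$. The chosen basis functions are denoted $f_i$ for $U$ and $e_j$ for $W$.

### 3.1. Basic constructions

**Definition 3.1.1.** Let $B$ be a unital C\*-algebra. A *$B$-valued measuring* from $W$ to $U$ is a unital $*$-homomorphism $\pi\colon\mathcal A_W\to\mathcal A_U\otimes B$ such that

1. $(\mu\otimes\mathrm{id})\pi(f)=\nu(f)1$ for all $f$;
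2. for each $\lambda\ne0$ we have $\pi(E^W_\lambda)\subseteq E^U_\lambda\otimes B$, and the matrix $u_\lambda$ given by $\pi(e_j)=\sum_if_i\otimes(u_\lambda)_{ij}$ is unitary.

For a word $\alpha=(\lambda_1,\dots,\lambda_n)$ of nonzero reals, put $E_\alpha=E_{\lambda_1}\otimes\dots\otimes E_{\lambda_n}$, with $E_\emptyset=\mathbb C$. Its product basis is indexed by multi-indices $I,J,\dots$, and a bar denotes reversal of a word or multi-index. Let $m_\alpha\colon E_\alpha\to L^2$ be pointwise multiplication, and set

$$M_{\beta,\alpha}=m_\beta^*m_\alpha\colon E_\alpha\to E_\beta .$$

The entries of $M_{\beta,\alpha}$ are integrals of products of basis functions. These finite matrices will replace the unbounded multiplication of $L^2$. Finally, $u_\alpha$ denotes the matrix with entries $(u_{\lambda_1})_{i_1j_1}\cdots(u_{\lambda_n})_{i_nj_n}$. It is unitary whenever the $u_\lambda$ are.

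**Proposition 3.1.2.** *Measurings correspond bijectively to families of matrices $u_\lambda$ over $B$, with self-adjoint entries, such that*

$$M^U_{\beta,\alpha}\,u_\alpha=u_\beta\,M^W_{\beta,\alpha}\qquad\text{for all words }\alpha,\beta.\tag{1}$$

*Proof.* Let $\pi$ be a measuring. The entries are self-adjoint because the bases are real, and multiplicativity gives

$$\pi\, m_\alpha=(m_\alpha\otimes\mathrm{id})\,u_\alpha.\tag{2}$$

Applying $\mu\otimes\mathrm{id}$ to products $\pi(g)^*\pi(f)$ yields $u_\beta^*M^U_{\beta,\alpha}u_\alpha=M^W_{\beta,\alpha}$. Since $u_\beta$ is unitary, (1) follows.

Conversely, assume (1). The cases $\{\alpha,\beta\}=\{\emptyset,(\lambda,\lambda)\}$ say that $u_\lambda$ is unitary. If $\sum_\alpha m_\alpha\xi_\alpha=0$, then $z=\sum_\alpha(m_\alpha\otimes\mathrm{id})u_\alpha\xi_\alpha$ satisfies

$$(m_\beta^*\otimes\mathrm{id})z=u_\beta m_\beta^*\sum_\alpha m_\alpha\xi_\alpha=0\qquad\text{for all }\beta .$$

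The images of the $m_\beta$ span $\mathcal A_U$, so $z=0$. Hence (2) defines a linear map $\pi$, which is a unital $*$-homomorphism by construction. It preserves integrals by (1) with $\beta=\emptyset$. ∎

Let $\mathcal T$ be the free unital $*$-algebra on self-adjoint generators $(u_\lambda)_{ij}$, and let $\mathcal P(U,W)$ be its quotient by the relations (1). The ideal of relations is $*$-closed, since taking adjoints of entries replaces $(\alpha,\beta)$ by $(\bar\alpha,\bar\beta)$. The generators are entries of unitary matrices, so $\mathcal P(U,W)$ has an enveloping C\*-algebra $P(U,W)$. We call it the *universal measuring algebra*.

**Proposition 3.1.3.** *Unital $*$-homomorphisms $P(U,W)\to B$ correspond naturally to $B$-valued measurings from $W$ to $U$. The algebras $P(U,W)$ are the hom-objects of a category of kernels enriched in compact quantum spaces.*

*Proof.* The first claim restates Proposition 3.1.2. Let $\pi$ be a $B$-valued measuring from $W$ to $U$, and $\pi'$ a $B'$-valued measuring from $W'$ to $W$. Then $(\pi\otimes\mathrm{id})\pi'$ preserves integrals and has unitary matrices $(u_\lambda)_{12}(u'_\lambda)_{13}$, so it is a $B\otimes B'$-valued measuring. This operation is associative, and the identity of $\mathcal A_W$ is a unit for it. By the universal property, it gives coassociative and counital maps $P(U,W')\to P(U,W)\otimes P(W,W')$ and $P(W,W)\to\mathbb C$. ∎

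### 3.2. Planar diagrams

We next relate the matrices $M_{\beta,\alpha}$ to planar densities.

**Definition 3.2.1.** A *layer* is a quadruple of words $(\gamma;\beta,\alpha;\gamma')$, regarded as going from $\gamma\alpha\gamma'$ to $\gamma\beta\gamma'$. Its *value* is $1_{E_\gamma}\otimes M^W_{\beta,\alpha}\otimes1_{E_{\gamma'}}$. A *diagram* $D$ is a finite, possibly empty, composable sequence of layers, and $Z_W(D)$ is the composite of their values. A diagram from $\emptyset$ to $\emptyset$ is *closed*.

Draw a layer as a horizontal strip containing one vertex, where the strands $\alpha$ end and the strands $\beta$ begin, while $\gamma$ and $\gamma'$ pass on either side. A closed diagram then becomes a loopless plane multigraph $F$ with edge labels $\lambda_e$. Summing over the basis index of each edge gives

$$Z_W(D)=\int\prod_{e=vw}P^W_{\lambda_e}(y_v,y_w)\prod_vd\nu(y_v).\tag{3}$$

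Every labelled simple planar graph arises in this way. Indeed, take a straight-line drawing (Fáry's theorem), rotate it so that the vertices have distinct heights, and cut it by horizontal lines between consecutive heights.

**Lemma 3.2.2.** *The following are equivalent:*

1. *$t(F,U)=t(F,W)$ for all simple planar graphs $F$;*
2. *$Z_U(D)=Z_W(D)$ for all closed diagrams $D$.*

*Proof.* For a loopless multigraph $F$, write $t(F;(K_e))$ for the integral obtained by placing a kernel $K_e$ on each edge $e$. It is multilinear, and for each edge $e$,

$$|t(F;(K_e))|\le\|K_e\|_1\prod_{e'\ne e}\|K_{e'}\|_\infty.\tag{4}$$

Let $S$ be the union of the spectra of $T_U$ and $T_W$. It is compact, and its nonzero points are isolated.

$(1)\Rightarrow(2)$. Choose real polynomials $q_{\lambda,n}$ converging to $\lambda^{-2}1_{\{\lambda\}}$ uniformly on $S$. For a bounded operator $A$, the kernel of $T_WAT_W$ is $\langle W(y,-),A\,W(y',-)\rangle$, which is bounded by $\|W\|_\infty^2\|A\|$. Hence the kernels of $T_W^2q_{\lambda,n}(T_W)$ converge to $P^W_\lambda$ in $L^\infty$, and likewise for $U$.

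Substitute these kernels in (3). Placing $T_W^k$ on an edge amounts to replacing that edge by a path of length $k$, and here $k\ge2$. We therefore obtain a linear combination of densities of simple planar graphs, with the same coefficients for $U$ and $W$. Now let $n\to\infty$ and use (4).

$(2)\Rightarrow(1)$. The kernels $W_s=\sum_{|\lambda|>s}\lambda P^W_\lambda$ are bounded and converge to $W$ in $L^2$ as $s\to0$. Applying (4) to one edge at a time gives

$$t(F,W)=\lim_{s_1\to0}\cdots\lim_{s_m\to0}t(F;W_{s_1},\dots,W_{s_m}).$$

Each term on the right is a finite linear combination of values (3), with the same coefficients as for $U$. ∎

### 3.3. Non-vanishing of the hom-objects

**Proposition 3.3.1.** *If $\mathcal P(U,W)\ne0$, then $U$ and $W$ have the same planar densities. Conversely, if they have the same planar densities, then $P(U,W)$ has a tracial state.*

*Proof.* For a layer $D=(\gamma;\beta,\alpha;\gamma')$, the entries of

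$$Z_U(D)\,u_{\gamma\alpha\gamma'}-u_{\gamma\beta\gamma'}\,Z_W(D)\tag{5}$$

are the relations (1) multiplied on both sides by monomials. Thus these entries span the ideal of relations in $\mathcal T$. By composing layers, $Z_U(D)1=Z_W(D)1$ in $\mathcal P(U,W)$ for every closed $D$. The first claim follows by Lemma 3.2.2.

For the converse, assume that $Z_U$ and $Z_W$ agree on closed diagrams.

*Comparison of diagrams.* Let $\mathcal C_W(\alpha,\beta)$ be the span of the $Z_W(D)$ for diagrams $D\colon\alpha\to\beta$. These spaces are closed under composition, adjoints, and tensoring with identities. The vector

$$c_\alpha=\sum_Je_J\otimes e_{\bar J}\in E_{\alpha\bar\alpha}$$

is the value of a diagram of nested layers $M_{(\lambda,\lambda),\emptyset}$, and $\mathrm{Tr}A=c_\alpha^*(A\otimes1)c_\alpha$ for $A\in\mathrm{End}(E_\alpha)$. Hence $\mathrm{Tr}(Z(D')^*Z(D))$ is the value of a closed diagram, so it is the same for $U$ and $W$. It follows that

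$$\theta\colon\mathcal C_W(\alpha,\beta)\to\mathcal C_U(\alpha,\beta),\qquad Z_W(D)\mapsto Z_U(D),$$

is a well-defined unitary for the Hilbert–Schmidt inner products. It respects identities and the three operations above. Let

$$\Phi_{\beta,\alpha}\colon\mathrm{Hom}(E^W_\alpha,E^W_\beta)\to\mathrm{Hom}(E^U_\alpha,E^U_\beta)$$

be the orthogonal projection onto $\mathcal C_W(\alpha,\beta)$ followed by $\theta$. We regard $\Phi_\alpha=\Phi_{\alpha,\emptyset}$ as a map $E^W_\alpha\to E^U_\alpha$.

*The functional.* The entries of the $u_\alpha$ form a basis of $\mathcal T$, so $(\mathrm{id}\otimes\tau)(u_\alpha)=\Phi_\alpha$ defines a linear functional $\tau$ with $\tau(1)=1$. For a layer $D\colon\alpha\to\beta$, the operator $Z_W(D)$ maps $\mathcal C_W(\emptyset,\alpha)$ into $\mathcal C_W(\emptyset,\beta)$, and its adjoint maps back. It therefore intertwines the two orthogonal projections, and so $Z_U(D)\Phi_\alpha=\Phi_\beta Z_W(D)$. By (5), $\tau$ descends to $\mathcal P(U,W)$.

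*Traciality.* The unitary flip $E_\alpha\otimes E_\beta\to E_\beta\otimes E_\alpha$ is given by

$$\xi\mapsto(c_{\bar\alpha}^*\otimes1_{\beta\alpha})(1_{\bar\alpha}\otimes\xi\otimes1_\alpha)\,c_{\bar\alpha}.$$

It thus maps $\mathcal C(\emptyset,\alpha\beta)$ onto $\mathcal C(\emptyset,\beta\alpha)$ and commutes with $\theta$. Hence it intertwines $\Phi_{\alpha\beta}$ and $\Phi_{\beta\alpha}$, which says that $\tau(ab)=\tau(ba)$ for monomials $a,b$.

*Positivity.* The map $A\mapsto(A\otimes1_{\bar\alpha})c_\alpha$ is a unitary $\mathrm{Hom}(E_\alpha,E_\beta)\to E_{\beta\bar\alpha}$, with inverse $\xi\mapsto(1_\beta\otimes c_{\bar\alpha}^*)(\xi\otimes1_\alpha)$. Both maps preserve the spaces $\mathcal C$ and commute with $\theta$, so they identify $\Phi_{\beta,\alpha}$ with $\Phi_{\beta\bar\alpha}$. Since $((u_\alpha)_{KL})^*=(u_{\bar\alpha})_{\bar K\bar L}$, we obtain

$$\tau\big((u_\beta)_{IJ}\,((u_\alpha)_{KL})^*\big)=\Phi_{\beta,\alpha}\big(|e_J\rangle\langle e_L|\big)_{IK}.\tag{6}$$

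Fix a finite set $\Gamma$ of words. Then $\bigoplus_{\alpha,\beta\in\Gamma}\mathcal C_W(\alpha,\beta)$ is a unital $*$-subalgebra of $\mathrm{End}(\bigoplus_{\alpha\in\Gamma}E^W_\alpha)$. The orthogonal projection onto it is the trace-preserving conditional expectation, and $\theta$ is a $*$-homomorphism on it. Therefore $\bigoplus\Phi_{\beta,\alpha}$ is completely positive. The numbers (6) form a principal submatrix of its Choi matrix, which is positive semidefinite. Hence $\tau(aa^*)\ge0$ for all $a\in\mathcal P(U,W)$.

Finally, for a generator $b$, unitarity shows that $1-b^2$ is a sum of squares of self-adjoint elements. The GNS representation of $\tau$ is therefore by bounded operators, and $\tau$ extends to a tracial state of $P(U,W)$. ∎

## 4. Quantum isomorphisms and graph limits

We now lift measurings from the algebras $\mathcal A_W$ to their modules $L^2(Y)$. Composition on this level provides a triangle inequality, and leads to Theorems 4.2.1 and 4.2.2.

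### 4.1. Quantum bijections

The following definition extends the quantum bijections of finite sets [MRV] to probability spaces.

**Definition 4.1.1.** A *quantum bijection* from $Y$ to $X$ consists of a nonzero Hilbert space $H$ and a unitary $V\colon L^2(Y)\otimes H\to L^2(X)\otimes H$ such that

1. $V(1\otimes\eta)=1\otimes\eta$ for all $\eta\in H$;
2. $\pi_V(f):=V(f\otimes1)V^*$ commutes with $g\otimes1$, for all $f\in L^\infty(Y)$ and $g\in L^\infty(X)$.

Its *defect* for kernels $U,W$ is $\|V(T_W\otimes1)-(T_U\otimes1)V\|$. A quantum bijection of defect zero is a *quantum isomorphism*. For graphons $U,W$, we let $\delta_q(U,W)$ be the infimum of the defects of all quantum bijections of $[0,1]$.

**Example 4.1.2.** An invertible measure-preserving map gives a quantum bijection with $H=\mathbb C$.

Suppose instead that $X$ and $Y$ are $n$-element sets with uniform measure, and write $V=(u_{xy})$. By (2), $\pi_V(1_y)$ is block diagonal, and by (1) its blocks are the $u_{xy}$. These are therefore projections, and the row and column sums are $1$ by (1) for $V$ and $V^*$. So $V$ is a *magic unitary*, and conversely every magic unitary is a quantum bijection. We recover the usual quantum isomorphism of finite graphs.

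**Lemma 4.1.3.** *The function $\delta_q$ is a pseudometric, and $\delta_q\le(4\delta_\square)^{1/4}$.*

*Proof.* The adjoint of a quantum bijection is a quantum bijection with the same defect. Given $V$ as above and a quantum bijection $(H',V')$ from $Z$ to $Y$, consider $V_{12}V'_{13}$, with auxiliary space $H\otimes H'$. It satisfies (1).

For (2), note that $\pi_{V'}(f)$ lies in the commutant of $L^\infty(Y)\otimes1$, which is $L^\infty(Y)\bar\otimes B(H')$. Conjugation by $V_{12}$ is normal and maps the elementary tensors of this algebra to operators commuting with $L^\infty(X)$. So $V_{12}V'_{13}$ is a quantum bijection, and its defect is at most the sum of the two defects.

The inequality follows from Example 4.1.2 and (G3). ∎

**Proposition 4.1.4.** *If $P(U,W)\ne0$, then $U^\circ$ and $W^\circ$ are quantum isomorphic.*

*Proof.* Represent $P(U,W)$ unitally on some $H\ne0$, and let $\pi$ be the resulting measuring. Put $V(f\otimes\eta)=\pi(f)(1\otimes\eta)$ for $f\in\mathcal A_W$. This map is isometric because $\pi$ preserves integrals. By (2) and unitarity of $u_\alpha$, it maps $m_\alpha(E^W_\alpha)\otimes H$ onto $m_\alpha(E^U_\alpha)\otimes H$. It thus extends to a unitary $L^2(Y^\circ)\otimes H\to L^2(X^\circ)\otimes H$ fixing each $1\otimes\eta$.

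For $f\in\mathcal A_W$ we have $V(f\otimes1)=\pi(f)V$, so $\pi_V(f)=\pi(f)$ commutes with $L^\infty(X^\circ)$. By weak density, the same holds for all $f\in L^\infty(Y^\circ)$. Finally, $V$ maps $E^W_\lambda\otimes H$ onto $E^U_\lambda\otimes H$ for each $\lambda\neq0$, so it intertwines $T_W$ and $T_U$. ∎

For the converse, approximate solutions are enough.

**Proposition 4.1.5.** *If there are quantum bijections $(H_n,V_n)$ from $Y$ to $X$ whose defects tend to zero, then $P(U,W)\ne0$.*

*Proof.* Write $\approx$ for equality of sequences of operators up to an error tending to zero in norm, and omit tensor factors $1_{H_n}$. From $V_nT_W\approx T_UV_n$ we get $V_np(T_W)\approx p(T_U)V_n$ for every polynomial $p$. Approximating $1_{\{\lambda\}}$ uniformly on the two spectra gives $V_nP^W_\lambda\approx P^U_\lambda V_n$ for $\lambda\ne0$. Put $u^n_\lambda=m_\lambda^*V_nm_\lambda$. Then

$$V_nm_\lambda\approx m_\lambda u^n_\lambda,\qquad(u^n_\lambda)^*u^n_\lambda\approx1,\qquad u^n_\lambda(u^n_\lambda)^*\approx1.\tag{7}$$

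Let $\iota$ denote the maps $\eta\mapsto1\otimes\eta$, and let $\pi_n=\pi_{V_n}$. Since $V_n\iota=\iota$, we have $(u^n_\lambda)_{ij}=\iota^*f_i\,\pi_n(e_j)\,\iota$. This is self-adjoint, because $f_i$ and $\pi_n(e_j)$ are commuting self-adjoint operators.

We claim that $V_nm_\alpha\approx m_\alpha u^n_\alpha$ for every word $\alpha$. This is clear for the empty word. Assume it for $\alpha$, and let $e_j$ be a basis function of $E^W_\lambda$. Using $\|\pi_n(e_j)\|=\|e_j\|_\infty$, condition (2) of Definition 4.1.1, and then (7), we get

$$\begin{aligned}V_n\,e_j\,m_\alpha(e_J)\,\iota&=\pi_n(e_j)\,V_n\,m_\alpha(e_J)\,\iota\approx\sum_I\pi_n(e_j)\,m_\alpha(f_I)\,\iota\,(u^n_\alpha)_{IJ}\\&=\sum_Im_\alpha(f_I)\,V_n\,e_j\,\iota\,(u^n_\alpha)_{IJ}\approx\sum_{i,I}f_i\,m_\alpha(f_I)\,\iota\,(u^n_\lambda)_{ij}(u^n_\alpha)_{IJ}.\end{aligned}$$

All sums are finite and all functions are bounded, so the errors do tend to zero. This proves the claim for the word $\lambda\alpha$.

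Consequently,

$$M^W_{\beta,\alpha}=(V_nm_\beta)^*(V_nm_\alpha)\approx(u^n_\beta)^*M^U_{\beta,\alpha}u^n_\alpha .$$

In the nonzero C\*-algebra $\prod_nB(H_n)/\bigoplus_nB(H_n)$, the sequences $(u^n_\lambda)_n$ therefore define unitary matrices with self-adjoint entries that satisfy (1). The universal property gives a unital map from $P(U,W)$ to this algebra. ∎

### 4.2. Planar densities and the quantum distance

**Theorem 4.2.1** (Sweedler theory for kernels). *For kernels $U$ and $W$, the following are equivalent:*

1. *$t(F,U)=t(F,W)$ for every simple planar graph $F$;*
2. *$\mathcal P(U,W)\ne0$;*
3. *$P(U,W)$ has a tracial state;*
4. *$U^\circ$ and $W^\circ$ are quantum isomorphic.*

*If $U$ and $W$ are graphons, these are also equivalent to*

5. *$\delta_q(U,W)=0$.*

*Proof.* The implications $(2)\Rightarrow(1)\Rightarrow(3)$ are Proposition 3.3.1, and $(3)\Rightarrow(4)$ is Proposition 4.1.4. Since $\mathcal P(U^\circ,W^\circ)=\mathcal P(U,W)$, Proposition 4.1.5 gives both $(4)\Rightarrow(2)$ and $(5)\Rightarrow(2)$.

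$(4)\Rightarrow(5)$. Pull $U^\circ$ and $W^\circ$ back to $X^\circ\times[0,1]$ and $Y^\circ\times[0,1]$. If $V$ is a quantum isomorphism of the reductions, then $V\otimes1_{L^2[0,1]}$ is one of these pullbacks. Both product spaces have separable atomless measure algebras, which are isomorphic to that of $[0,1]$ by Carathéodory's theorem. Transporting along such isomorphisms gives graphons $U',W'$ with $\delta_q(U',W')=0$.

These graphons have the same densities as $U$ and $W$, respectively, for all simple graphs. Hence $\delta_\square(U,U')=\delta_\square(W,W')=0$ by (G2), and Lemma 4.1.3 gives $\delta_q(U,W)=0$. ∎

**Theorem 4.2.2** (Planar graph limits).

1. *For every $\epsilon>0$ there is $k$ with the following property. If graphons $U,W$ satisfy $|t(F,U)-t(F,W)|\le1/k$ for all simple planar $F$ with at most $k$ vertices, then $\delta_q(U,W)<\epsilon$.*
2. *For each simple planar $F$, the function $t(F,-)$ is uniformly continuous for $\delta_q$.*
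3. *Graphons form a compact pseudometric space under $\delta_q$. A sequence of graphons is $\delta_q$-convergent if and only if its density converges for every simple planar graph.*

*Proof.* By Lemma 4.1.3, $\delta_q$ is continuous for $\delta_\square$. Compactness thus follows from (G1).

Suppose that (1) fails, and choose a counterexample $(U_k,W_k)$ for each $k$. By (G1), a subsequence converges in cut distance to some pair $(U,W)$. This pair has equal planar densities by (G2), while $\delta_q(U,W)\ge\epsilon$. This contradicts Theorem 4.2.1.

If (2) fails, the same argument produces $U,W$ with $\delta_q(U,W)=0$ and $t(F,U)\ne t(F,W)$, again a contradiction.

By (1) and (2), a sequence is $\delta_q$-Cauchy exactly when all its planar densities converge. Together with compactness, this proves (3). ∎

**Remark 4.2.3.** For twin-free graphs with the same number of vertices, the equivalence $(1)\Leftrightarrow(4)$ of Theorem 4.2.1 is the theorem of [MR], and $(2)\Leftrightarrow(3)$ is due to [BCE+]. The class of planar graphs cannot be enlarged in Theorem 4.2.2(2). Indeed, Roberson [Rob] showed that for every non-planar $F$ there are quantum isomorphic graphs with different numbers of homomorphisms from $F$. Thus $t(F,-)$ is $\delta_q$-continuous if and only if $F$ is planar.

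**Remark 4.2.4.** The proof of Theorem 4.2.2 gives no explicit bound on $k$. We also do not know whether, for finite graphs, the infimum defining $\delta_q$ can be taken over magic unitaries between their blow-ups.

## 5. Isometric actions on metric spaces

In this last section the kernel is a metric. We show that a Lipschitz inequality forces a family of maps to be a measuring (Proposition 5.1.2), and deduce Chirvasitu's conjecture (Theorem 5.2.2).

### 5.1. Non-expansive families

Let $(X,d_X,\mu)$ and $(Y,d_Y,\nu)$ be compact metric spaces with probability measures of full support. The operator $T_{d_X}$ maps $L^2(X)$ into $C(X)$, so its eigenfunctions with nonzero eigenvalue are continuous.

These eigenfunctions separate points. Indeed, if they all agree at $x$ and $x'$, then $d_x-d_{x'}$ is orthogonal to them. It is also orthogonal to the kernel of $T_{d_X}$, since a continuous function that vanishes almost everywhere vanishes everywhere. So $d_x=d_{x'}$ and $x=x'$. Hence $d_X$ is its own reduction, and Theorem 4.2.1 gives a planar counterpart of Gromov's reconstruction theorem for metric measure spaces.

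**Corollary 5.1.1.** *The moments $\int\prod_{vw\in E(F)}d(x_v,x_w)$ of $X$ and $Y$ agree for all simple planar $F$ if and only if there is a quantum bijection from $Y$ to $X$ intertwining $T_{d_Y}$ and $T_{d_X}$.*

A unital $*$-homomorphism $\pi\colon C(Y)\to C(X)\otimes B$ is called *non-expansive* if

$$\|\pi_x(f)-\pi_{x'}(f)\|\le d_X(x,x')$$

for all $x,x'$ and all real $1$-Lipschitz functions $f$.

**Proposition 5.1.2.** *Let $B$ have a faithful tracial state $\tau$, and let $\pi$ be non-expansive with $(\mu\otimes\mathrm{id})\pi=\nu(-)1$. If $\iint d_X=\iint d_Y$ and $\iint d_X^2=\iint d_Y^2$, then $\pi$ restricts to a measuring from $d_Y$ to $d_X$.*

*Proof.* Left and right multiplication on $L^2(B,\tau)$ commute. Hence, for each $x,x'$, the formula

$$R(f\otimes g)(x,x')=\tau\big(\pi_x(f)\,\pi_{x'}(g)\big)$$

extends to a state on $C(Y\times Y)$. We obtain a unital positive map $R\colon C(Y\times Y)\to C(X\times X)$ with $(\mu\otimes\mu)R=\nu\otimes\nu$. By Jensen's inequality, it extends to a contraction between the $L^2$ spaces.

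We first show that $Rd_Y=d_X$. Take a finite partition of unity $(\varphi_k)$ on $Y$, with $\varphi_k$ supported in the $\epsilon$-ball around a point $y_k$. Then $d_Y\le\epsilon+\sum_k\varphi_k\otimes d_{y_k}$. Non-expansiveness gives $\pi_{x'}(d_{y_k})\le\pi_x(d_{y_k})+d_X(x,x')$. Since $\tau(ab)\ge0$ for $a,b\ge0$,

$$Rd_Y(x,x')\le\epsilon+\sum_k\tau\big(\pi_x(\varphi_kd_{y_k})\big)+d_X(x,x')\le d_X(x,x')+2\epsilon .$$

Thus $Rd_Y\le d_X$. The two sides are continuous and have the same integral, so they are equal.

Complete the chosen eigenfunctions of $T_{d_X}$ to a real orthonormal basis $(f_i)$ of $L^2(X)$, with eigenvalues $\lambda_i$, zero now allowed. Let $(e_j)$ be the chosen eigenfunctions of $T_{d_Y}$, with eigenvalues $\lambda'_j\ne0$. Put

$$u_{ij}=\int f_i(x)\,\pi_x(e_j)\,d\mu(x),\qquad w_{ij}=\tau(u_{ij}^2)\ge0 .$$

Parseval's identity gives $\sum_iw_{ij}=\nu(e_j^2)=1$. For a finite set $J$ of indices, the function $z=f_i-\sum_{j\in J}\pi(e_j)u_{ij}$ satisfies $\int z^*z\,d\mu=1-\sum_{j\in J}u_{ij}^2$. Hence $\sum_jw_{ij}\le1$.

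Expanding $d_X$ and $d_Y$ in eigenfunctions, we find

$$\sum_{i,j}\lambda_i\lambda'_jw_{ij}=\langle d_X,Rd_Y\rangle=\|d_X\|_2^2=\sum_i\lambda_i^2 .$$

By hypothesis, $\sum_j\lambda_j'^2=\sum_i\lambda_i^2$. Therefore

$$\sum_{i,j}(\lambda_i-\lambda'_j)^2\,w_{ij}=-\sum_i\lambda_i^2\Big(1-\sum_jw_{ij}\Big).$$

The left side is nonnegative and the right side is nonpositive, so both vanish.

As $\tau$ is faithful, $u_{ij}=0$ whenever $\lambda_i\ne\lambda'_j$. This means that $\pi(E^{d_Y}_\lambda)\subseteq E^{d_X}_\lambda\otimes B$ for every $\lambda\ne0$. Preservation of integrals gives $u_\lambda^*u_\lambda=1$, so $u_\lambda u_\lambda^*$ is a projection. Its diagonal entries have trace $\sum_jw_{ij}=1$, and hence it is the identity. ∎

### 5.2. Equivalence of the notions of isometry

To apply the proposition, we need an invariant measure of full support. For (D)-isometric actions this follows from [Chi, Proposition 3.10]. The next lemma makes no isometry assumption.

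**Lemma 5.2.1.** *Every faithful action $\rho$ on a compact metric space $X$ preserves a probability measure of full support.*

*Proof.* Each measure $\mu_x=h\circ\rho_x$ is invariant, by invariance of $h$. We show that $x$ lies in its support $O$. Then $\sum_{n\ge1}2^{-n}\mu_{x_n}$ is as required, for any dense sequence $(x_n)$.

Let $N$ be a subspace as in (Q3), with a real basis $(g_j)$, and write $\rho(g_j)=\sum_ig_i\otimes v_{ij}$. The corepresentation $v$ is invertible and has self-adjoint entries. The matrix $G=(\mathrm{id}\otimes h)(v^*v)$ is positive definite, satisfies $v^*Gv=G$, and is real by (Q4). After a real change of basis, we may therefore assume that $v$ is unitary.

Put $k(z,z')=\sum_jg_j(z)g_j(z')$ and $s(z)=k(z,z)$. Unitarity gives $\rho(s)=s\otimes1$, so $s$ is constant on $O$, with value $s(x)$.

Fix $n$. Let $g_J$ range over the products of $n$ basis functions, and let $a$ be the real column vector $(g_J(x))_J$. By (Q2), $\Pi=(\mathrm{id}\otimes h)(v^{\otimes n})$ is an orthogonal projection. The real row vector $(\mu_x(g_J))_J$ equals $a^{t}\Pi$. Hence

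$$\int k(x,z)^n\,d\mu_x(z)=a^t\Pi a=\|a^t\Pi\|^2=\iint k(z,z')^n\,d\mu_x(z)\,d\mu_x(z').$$

So the bounded random variables $k(x,-)$ and $k(-,-)$ have the same law. Comparing supports gives $k(\{x\}\times O)=k(O\times O)$, and this set contains $s(x)$. Thus some $z\in O$ satisfies $k(x,z)=s(x)=s(z)$, which forces $g_j(z)=g_j(x)$ for all $j$.

The points of $O$ that agree with $x$ on $N$ therefore form a nonempty closed set. By (Q3) and compactness, some point of $O$ agrees with $x$ on all of $C(X)$. Hence $x\in O$. ∎

**Theorem 5.2.2** (Isometric actions). *An action of a compact quantum group on a compact metric space is Lipschitz-contractive if and only if it is (D)-isometric.*

*Proof.* One direction is the theorem of [Chi]. Suppose that $\rho$ is Lipschitz-contractive. The norm of a self-adjoint element is attained on states, so $\rho$ is non-expansive, and hence so is $\rho^r=(\mathrm{id}\otimes r)\rho$.

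Choose an invariant measure $\mu$ by Lemma 5.2.1. By (Q4), Proposition 5.1.2 applies with $Y=X$, $B=Q_r$ and $\tau=h$. So $\rho^r$ restricts to a measuring from $d$ to itself.

Fix $\lambda\ne0$, with basis $(f_i)$ of $E_\lambda$. By coassociativity, the unitary matrix $u_\lambda$ is a corepresentation of $Q_r$. By (Q2), its entries are $r(u_{ij})$ for self-adjoint elements $u_{ij}\in\mathcal Q$ with $\kappa(u_{ij})=u_{ji}$. By (Q1) we have $(\rho\otimes\mathrm{id})\rho^r=(\mathrm{id}\otimes\Delta')\rho^r$, and evaluating at $f_j$ gives

$$\sum_k\rho(f_k)\otimes r(u_{kj})=\sum_{i,k}f_i\otimes u_{ik}\otimes r(u_{kj}).$$

Applying the counit of $r(\mathcal Q)$ to the last factor yields

$$\rho(f_j)=\sum_if_i\otimes u_{ij}\quad\text{in }C(X)\otimes Q.\tag{8}$$

Now let $(f_i)$ be a real orthonormal basis of all of $L^2(X,\mu)$ as in Proposition 5.1.2. We integrate the continuous $Q$-valued functions $\rho_y(d_x)$ and $\kappa(\rho_x(d_y))$ against $f_i(x)f_j(y)$. In $C(X)$ we have $\int f_i(x)\,d_x\,d\mu(x)=\lambda_if_i$, where the right side is zero if $\lambda_i=0$.

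By (8), both integrals vanish unless $\lambda_i=\lambda_j=\lambda\ne0$. In that case they equal $\lambda u_{ji}$ and $\lambda\kappa(u_{ij})$, respectively, and these coincide. The two functions thus agree almost everywhere. Since they are continuous and $\mu$ has full support, they agree everywhere, so $\rho$ is (D)-isometric. ∎

**Corollary 5.2.3.** *All the notions of isometric action in the tower of [Chi] are equivalent.*

*Proof.* By [Chi], each of them is implied by (D)-isometry and implies Lipschitz-contractivity. ∎
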